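\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BP}{\mathbb P}
\newcommand{\BZ}{\mathbb Z}\newcommand{\oO}{\mathcal O}\newcommand{\CW}{\mathcal W}
\newcommand{\Mb}{\overline M}\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\Exp}{Exp}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Lef}{Lef}

\title{The mapping class group decomposition of the cohomology of twisted character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We decompose each cohomology group of the twisted $\mathrm{PGL}_n$ character variety of a closed surface into irreducible representations of the mapping class group, for all ranks and all genera $g\geq2$. The multiplicities are equivariant Euler characteristics of Howe dual bundles on one variety, independent of the genus: the reduced Hilbert scheme of $n$ points on the product of an elliptic curve and a line. Summed over all degrees, they become Riemann--Roch numbers on a generalised Kummer variety. As applications, we compute the $\mathrm{SL}_n(\BC)$ analogues of Frohman's invariants of fibred knots, and we determine the Chern numbers of the generalised Kummer variety of dimension $2p-2$ modulo $p^4$ for every odd prime $p$.
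\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
Fix a closed oriented surface $\Sigma$ of genus $g\geq2$ and coprime integers $n,d$ with $n\geq 2$. The twisted character varieties of $\Sigma$ are
\[
M_n=\Big\{(A_a,B_a)\in \mathrm{GL}_n(\BC)^{2g}\ \Big|\ \prod_a[A_a,B_a]=e^{2\pi i d/n}\Big\}\Big/\mathrm{PGL}_n,
\qquad \Mb_n=M_n/(\BC^*)^{2g}.
\]
The orbifold $\Mb_n$ has dimension $2N$, where $N=(g-1)(n^2-1)$. The mapping class group acts on $H^*(\Mb_n,\BC)$ through an algebraic representation of $\Sp(V)$, where $V=H^1(\Sigma,\BC)$. We study which irreducible representations occur, in which degrees, and how often.

In ranks two and three the answer can be read from the Morse theory of Hitchin and Gothen \cite{Hit,Got}; see also \cite{HT}. In higher rank, the work of Schiffmann and Mellit \cite{Sch,Mel} encodes the character of this representation in a plethystic logarithm. That formula gives an algorithm for each pair $(n,g)$, but we know of no formula for the individual multiplicities in the literature.

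Our results are:
\begin{itemize}
\item a formula for the multiplicity of each irreducible representation in each $H^i(\Mb_n)$, cf.~Theorem~\ref{thm:graded};
\item a Riemann--Roch formula for the total multiplicities and their dependence on $g$, cf.~Theorem~\ref{thm:total} and Corollary~\ref{cor:genus};
\item the $\mathrm{SL}_n(\BC)$ Casson invariants of fibred knots, cf.~Corollary~\ref{cor:casson};
\item the recovery of all Chern numbers of generalised Kummer varieties from Lefschetz numbers, with new congruences, cf.~Corollary~\ref{cor:chern}.
\end{itemize}

\subsection{The decomposition}\label{sec:setup}
Let $B$ be an abelian variety of dimension $h\in\{1,2\}$, and consider the group surface $S=B\times\BA^{2-h}$. For $h=1$ we let $\BC^*$ scale $\BA^1$, and $q$ denotes the character of the coordinate function. For $h=2$ we put $q=1$.

Let $K_n(S)\subset S^{[n]}$ be the fibre over $0$ of the summation map $S^{[n]}\to S$. It is a holomorphic symplectic variety of dimension $2n-2$. For $h=2$ it is the generalised Kummer variety. It carries the following equivariant bundles.
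\begin{itemize}
\item The line bundle $D=\det\oO^{[n]}$.
\item For each partition $\lambda$ with at most $n-1$ parts, the traceless Schur bundle $\Omega_\lambda\subset\Omega^{\otimes|\lambda|}$. It is associated with the irreducible representation of $\Sp_{2n-2}$ of highest weight $\lambda$.
\end{itemize}
The group $S[n]\cong(\BZ/n)^{2h}$ acts on $K_n(S)$ by translation. Fix a character $\omega$ of $S[n]$ of order $n$, and write $\chi(\,\cdot\,)_\omega$ for the $\omega$-isotypic part of the equivariant Euler characteristic.

Let $V_\mu$ be the irreducible representation of $\Sp(V)$ of highest weight $\mu$. If $\lambda$ has at most $n-1$ parts, all at most $g$, set
\[
\lambda^\dagger=(n-1-\lambda'_g,\ \dots,\ n-1-\lambda'_1),
\]
where $\lambda'$ is the conjugate partition. The $\lambda^\dagger$ are exactly the highest weights $\mu$ with $\mu_1\leq n-1$.

\begin{theorem}\label{thm:graded}
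Let $E$ be an elliptic curve. Every irreducible summand of $H^*(\Mb_n)$ is of the form $V_{\lambda^\dagger}$, and
\[
\sum_i\big[H^i(\Mb_n):V_{\lambda^\dagger}\big]\,t^i
=(-1)^{n-1}\,t^{2N-|\lambda^\dagger|}\;
\chi\big(K_n(E\times\BA^1),\ \Omega_\lambda\otimes D^{g-1}\big)_\omega\Big|_{q=t^{-2}}.
\]
\end{theorem}

\begin{theorem}\label{thm:total}
Let $A$ be an abelian surface. Then
\[
\big[H^*(\Mb_n):V_{\lambda^\dagger}\big]=(-1)^{n-1}\,\chi\big(K_n(A),\ \Omega_\lambda\otimes D^{g-1}\big)_\omega .
\]
\end{theorem}

For fixed $\lambda$, the genus enters these Euler characteristics only through the power of $D$. This has the following consequence, in which $\mu(k)$ is the M\"obius function.

\begin{corollary}\label{cor:genus}
Fix $n$ and $\lambda$. For $g\geq\max(2,\lambda_1)$, the multiplicity of $V_{\lambda^\dagger}$ in $H^*(\Mb_n)$ is a quasi-polynomial in $g$ of period dividing $\gcd(2,n)$. Its leading term is
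\[
\operatorname{rk}(\Omega_\lambda)\,\frac{n^{n-4}}{(n-1)!}\,g^{2n-2}.
\]
The representation of highest weight $(n-1,\dots,n-1)$ has multiplicity
\[
\frac1{n^3}\sum_{m\mid n}(-1)^{g(n-m)}\mu(n/m)\binom{m(g-1)^2-1}{m-1}.
\]
\end{corollary}

\subsection{Casson invariants}
Frohman \cite{Fro} defined $\mathrm{SU}(n)$ Casson invariants of a fibred knot as Lefschetz numbers of its monodromy on twisted unitary character varieties. Boden and Nicas \cite{BN} expressed them through the Conway polynomial. We treat the complex group.

For $\gamma\in\Sp(V)$ write
\[
\Delta_\gamma(t)=t^{-g}\det(t-\gamma)=\sum_{j}C_{2j}\,(t-2+t^{-1})^j .
\]
For $m\geq1$, let $\pm x_1,\dots,\pm x_{m-1}$ be the Chern roots of $K_m(A)$, and set
\begin{equation}\label{eq:P}
P_m(\gamma)=\frac{(-1)^{m-1}}{m^4}\int_{K_m(A)}\td\cdot\, e^{(g-1)c_1(D)}\prod_{i=1}^{m-1}\Delta_\gamma(e^{x_i}).
\end{equation}
This is a universal polynomial in $g$ and $C_0,C_2,\dots,C_{2m-2}$.

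\begin{corollary}\label{cor:casson}
Consider a fibred knot of genus $g$ in an integral homology sphere, whose monodromy acts on $V$ by $\gamma$. The Lefschetz number of the monodromy on the twisted $\mathrm{SL}_n(\BC)$ character variety is
\[
\sum_{k\mid n}\frac{\mu(k)}{k^3}\,\det(1+\gamma+\dots+\gamma^{k-1})\,P_{n/k}(\gamma^k).
\]
In particular it is independent of $d$, and is determined by the Alexander polynomial.
\end{corollary}

\subsection{Chern numbers}
For $\gamma\in\Sp(V)$ with eigenvalues $\alpha_a^{\pm1}$, put $w_a=2-\alpha_a-\alpha_a^{-1}$. Let
\[
\Lef_n(\gamma)=\sum_i(-1)^i\tr\big(\gamma\mid H^i(M_n)\big)\in\BZ[w_1,\dots,w_g],
\]
where we allow $M_1=(\BC^*)^{2g}$.

\begin{corollary}\label{cor:chern}
Up to terms of higher degree in the $w_a$,
\[
\sum_{k\mid n}\frac{\Lef_{n/k}(\gamma^k)}{k^3}
=\frac1{n^4}\sum_{\nu_1+\dots+\nu_g=n-1}\Big(\int_{K_n(A)}c_{2\nu_1}\cdots c_{2\nu_g}\Big)\prod_aw_a^{\,n-\nu_a}.
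\]
If $p$ is an odd prime and $\nu$ is a partition of $p-1$, then
\[
\int_{K_p(A)}\prod_ac_{2\nu_a}\ \equiv\ p\prod_a\frac{2p}{2p-\nu_a}\binom{2p-\nu_a}{\nu_a}\pmod{p^4}.
\]
Hence $c_{2p-2}$ and $c_{p-1}^2$ have $p$-adic valuation exactly $3$, and every other Chern number of $K_p(A)$ is divisible by $p^4$.
\end{corollary}

This sharpens, for odd primes, the divisibility by $n^3$ that Nieper-Wi{\ss}kirchen observed for $n\leq8$ \cite{NW}.

\subsection{Strategy of the proof}
There are three steps.
\begin{enumerate}
\item Mellit's point count determines the graded character of $H^*(M_n)$ (Section~\ref{sec:char}).
\item His generating series is an Euler characteristic on the Hilbert schemes of $\BA^2$. Universality transports it from toric surfaces to $S$, where it computes an index on $K_n(S)$ (Section~\ref{sec:univ}).
\item The M\"obius terms of the plethystic logarithm are the fixed point contributions of the translations in $S[n]$. Howe duality then separates the irreducible summands (Section~\ref{sec:transl}).
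\end{enumerate}

\subsection{Earlier work}
The principal input is the theorem of Schiffmann and Mellit. Passing from Frobenius elements to the whole symplectic group by density is also an argument of \cite{Sch}.

The interpretation of Mellit's series on the Hilbert schemes of $\BA^2$ appears in \cite{CDP}. Universality on projective surfaces is due to Ellingsrud, G\"ottsche and Lehn \cite{EGL}. For $C\times\BA^1$ we use the method applied to local curves in \cite{Mon1,Mon2}. Extracting Kummer invariants from the lowest order term in a line bundle follows \cite{NW}.

The bundles $(\Lambda^\bullet\Omega)^{\otimes g}$, with their $\Sp_{2g}$-symmetry, occur in Rozansky--Witten theory \cite{RW}. The part of the $\mathrm{SL}_n$ cohomology that does not come from $\Mb_n$ is studied in \cite{Lar}.

\subsection{Future directions}
Our formulas are indices, not cancellation-free counts, and we construct no map between the two sides. It would be interesting to know whether the $\omega$-isotypic cohomology is concentrated in degree $n-1$.

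Corollary~\ref{cor:chern} restates the positivity of the Chern numbers of $K_n(A)$, asked in \cite{NW,OSV}, in terms of Lefschetz numbers. We do not settle that question.

\section{Character varieties}\label{sec:char}

\subsection{Tautological classes}
The variety $M_n$ is diffeomorphic to the moduli space of stable Higgs bundles of rank $n$ and degree $d$, compatibly with the universal projective bundles \cite{HT}. We have
\[
H^*(M_n)=\Lambda^\bullet V\otimes H^*(\Mb_n).
\]
By Markman's theorem \cite{Mar}, the second factor is generated by the K\"unneth components of the characteristic classes $c_2,\dots,c_n$ of the universal projective bundle.

The mapping class group fixes the generators of even degree. The generators of odd degree form copies of $V$. The ideal of relations is therefore stable under $\Sp_{2g}(\BZ)$, hence under its Zariski closure $\Sp(V)$.

The element $-1\in\Sp(V)$ acts on $H^i$ by $(-1)^i$. We may thus extend the action to $\GSp(V)$ by letting a scalar $t$ act on $H^i$ by $t^i$.

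\subsection{Mellit's formula}
For a partition $\rho$, with arm and leg lengths $a$ and $l$, put
\[
N_\rho(u)=\prod_{\Box\in\rho}\big(q^{a}-uz^{l+1}\big)\big(q^{a+1}-u^{-1}z^{l}\big).
\]
Define $H_n(q,z)$, which also depends on $\alpha_1,\dots,\alpha_g$, by
\begin{equation}\label{eq:mellit}
\mathsf Z(T;q,z):=\sum_\rho T^{|\rho|}\,\frac{\prod_{a=1}^gN_\rho(\alpha_a^{-1})}{N_\rho(1)}
=\Exp\Big(-\sum_{n\geq1}\frac{H_n(q,z)\,T^n}{(1-q)(1-z)}\Big).
\end{equation}
Here $\Exp f=\exp\sum_k\psi_k(f)/k$, and $\psi_k$ raises all variables to the $k$-th power. The series is symmetric in $q$ and $z$. It is invariant under permuting the $\alpha_a$ and under $\alpha_a\mapsto qz/\alpha_a$.

\begin{theorem}[\cite{Sch,Mel}]\label{thm:mellit}
Each $H_n$ is a Laurent polynomial in $q,z,\alpha_1,\dots,\alpha_g$. Let $C$ be a smooth projective curve of genus $g$ over a finite field $\mathbb F_q$ of large characteristic, with Frobenius eigenvalues $\alpha_a,\,q/\alpha_a$. Then the moduli space of stable Higgs bundles of rank $n$ and coprime degree on $C$ has $q^{(g-1)n^2+1}H_n(q,1)$ points over $\mathbb F_q$.
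\end{theorem}

We abbreviate
\[
\sH_n=H_n(q,1),\qquad J=\sH_1=\prod_a(1-\alpha_a)(1-q/\alpha_a).
\]

\begin{prop}\label{prop:char}
Let $\gamma\in\GSp(V)$ have multiplier $q$ and eigenvalues $\alpha_a,\,q/\alpha_a$. Then
\[
\sum_i(-1)^i\tr\big(\gamma^{-1}\mid H^i(\Mb_n)\big)=q^{-N}\,\sH_n/J .
\]
In particular $\Lef_n=\sH_n|_{q=1}$.
\end{prop}

\begin{proof}
The supertrace of $\gamma^{-1}$ on $\Lambda^\bullet V$ is $q^{-g}J$. So it suffices to prove
\begin{equation}\label{eq:GL}
\sum_i(-1)^i\tr\big(\gamma^{-1}\mid H^i(M_n)\big)=q^{-(g-1)n^2-1}\,\sH_n .
\end{equation}
Both sides are regular class functions on $\GSp(V)$, by the invariance noted above.

Let $U$ be the scheme over $\BZ[1/2\ell]$ of monic squarefree polynomials $f$ of degree $2g+1$, carrying the family of curves $y^2=f(x)$. Replace $U$ by a dense open subscheme with two properties: Theorem~\ref{thm:mellit} applies at all its closed points, and the $\ell$-adic cohomology sheaves of the relative Higgs moduli space are lisse and commute with base change.

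Let $\varrho\colon\pi_1(U)\to\GSp(V)$ be the monodromy on $H^1$ of the curves. Its image is Zariski dense. Indeed, the geometric monodromy is dense in $\Sp(V)$ by \cite{AC}, and the multiplier has infinite image.

The class $c_j$ of the universal projective bundle is invariant after a Tate twist by $j$. Hence $\pi_1(U)$ acts on the generators, and so on all of $H^*(M_n)$, through $\varrho$.

The moduli space is smooth of dimension $2(g-1)n^2+2$. The trace formula, Poincar\'e duality and Theorem~\ref{thm:mellit} therefore give \eqref{eq:GL} when $\gamma$ is the image of a geometric Frobenius element. Such elements are Zariski dense by Chebotarev's theorem \cite{Ser}. This proves \eqref{eq:GL}.

For the last claim, note that an element of $\Sp(V)$ is conjugate to its inverse.
\end{proof}

\section{Universality}\label{sec:univ}

\subsection{A multiplicative series}
For a smooth variety $X$ of dimension $2m$, define
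\[
\CW(X)=\prod_{a=1}^g(-\alpha_a)^m\,\Lambda_{-1/\alpha_a}\Omega_X .
\]
This class is multiplicative under products of varieties. If $\Omega_X$ has $K$-theoretic roots $\xi_i,\,q/\xi_i$, then
\begin{equation}\label{eq:W}
\CW(X)=\prod_{i=1}^m\prod_{a=1}^g\big(\xi_i+q/\xi_i-\alpha_a-q/\alpha_a\big).
\end{equation}
In particular $\CW(S)=J$ for the group surfaces of Section~\ref{sec:setup}.

Let $Y$ be a surface of one of the following kinds, equipped with a line bundle $L$.
\begin{enumerate}
\item[(a)] A smooth projective surface, with trivial torus action.
\item[(b)] A product $C\times\BA^1$, where $C$ is a smooth projective curve. The torus scales $\BA^1$, and $L$ is pulled back from $C$.
\end{enumerate}
Put $L_n=\det L^{[n]}\otimes D^{-1}$ and
\[
Z(Y,L)=\sum_{n\geq0}(-T)^n\,\chi\big(Y^{[n]},\ \CW\otimes D^{g-1}\otimes L_n\big).
\]
Since $H_n$ is symmetric in $q,z$, substituting the roots of $\Omega_Y$ for them defines a $K$-theory class $H_n(\Omega_Y)$ on $Y$.

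\begin{prop}\label{prop:univ}
We have
\[
Z(Y,L)=\Exp\Big(-\sum_{n\geq1}T^n\,\chi\big(Y,\ H_n(\Omega_Y)\otimes L^n\big)\Big).
\]
\end{prop}

\begin{proof}
\emph{Step I: toric surfaces.} Consider a chart $\BA^2$ with cotangent weights $q,z$. At the monomial ideal $\rho$, the cotangent space of the Hilbert scheme and the fibre of $D$ are
\[
\Omega=\sum_{\Box\in\rho}\big(q^{a+1}z^{-l}+q^{-a}z^{l+1}\big),\qquad D=\prod_{\Box\in\rho}q^az^l .
\]
Thus $N_\rho(u)=(-u)^{-|\rho|}\,D\cdot\Lambda_{-u}\Omega$.

By localisation, the fully equivariant series $Z(Y,L)$ is a product over the fixed points $y\in Y$. The factor of $y$ is $\mathsf Z(TL_y;q_y,z_y)$, where $q_y,z_y$ are its cotangent weights. Now apply \eqref{eq:mellit}, and then localisation on $Y$. This gives the claimed identity equivariantly. We may restrict it to the trivial torus in case (a), and to the scaling torus in case (b).

\emph{Step II: projective surfaces.} Apply \cite[Theorem~4.2]{EGL} to the class $L+(g-2)\oO$, whose tautological class has determinant $L_n\otimes D^{g-1}$. It shows that $\log Z(Y,L)$ is a universal linear function of $L^2$, $LK_Y$, $K_Y^2$ and $c_2(Y)$. By Riemann--Roch, so is the logarithm of the right-hand side. Toric pairs span the space of these four numbers, so Step I applies.

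\emph{Step III: products $C\times\BA^1$.} We allow $C$ to be disconnected. A fixed subscheme is a chain of effective divisors $F_0\geq F_1\geq\cdots$ on $C$. Taking successive differences identifies the fixed locus with
\[
\coprod_{\sum jm_j=n}\ \prod_jC^{(m_j)} .
\]
For a finite subscheme $\zeta$ of a smooth surface, the tangent space of the Hilbert scheme has class
\begin{equation}\label{eq:tangent}
\chi(\oO,\oO_\zeta)+\chi(\oO_\zeta,\oO)-\chi(\oO_\zeta,\oO_\zeta).
\end{equation}
So all the classes in the localisation formula are pushforwards along $C$ of universal expressions in $q$, $L$, $\omega_C$ and the $\oO(F_j)$.

Pull back to the ordered product $C^{\sum m_j}$ and apply Grothendieck--Riemann--Roch. The integrand becomes a universal polynomial in $\chi(\oO_C)$, $\deg L$, the diagonal classes, and the pullbacks of $c_1(L)$ and $c_1(\omega_C)$. The normal bundle of a diagonal is $\omega_C^{-1}$. Hence each monomial integrates to a universal polynomial in $\chi(\oO_C)$ and $\deg L$.

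Thus every coefficient of $\log Z$ is a polynomial in these two numbers. It is also additive under disjoint unions of curves, so it is linear. The logarithm of the right-hand side is linear by Riemann--Roch on $C$. By Step I, the two sides agree on $(\BP^1,\oO)$ and $(\BP^1,\oO(1))$, and these pairs span.
\end{proof}

\subsection{Group surfaces}
Return to $S=B\times\BA^{2-h}$, with the convention $q=1$ if $h=2$. Put
\[
\theta=\begin{cases}1-q&h=1,\\1&h=2,\end{cases}
\qquad\qquad R_n=\chi\big(K_n(S),\ \CW\otimes D^{g-1}\big).
\]

\begin{prop}\label{prop:group}
We have
\begin{equation}\label{eq:group}
\frac{(-1)^{n-1}}{n^{2h}}\,\frac{JR_n}{\theta}=\sum_{k\mid n}\frac1{k^{h+1}}\,\psi_k\Big(\frac{\sH_{n/k}}{\theta}\Big).
\end{equation}
In particular $R_n$ depends on $B$ only through $h$. Equivalently,
\begin{equation}\label{eq:inverse}
\frac{\sH_n}{\theta}=\frac1{n^{2h}}\sum_{km=n}\mu(k)\,k^{h-1}(-1)^{m-1}\,\psi_k\Big(\frac{JR_m}{\theta}\Big).
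\end{equation}
\end{prop}

\begin{proof}
Choose an ample line bundle $L$ on $B$, and let $e=\chi(B,L)$. The roots of $\Omega_S$ are $q$ and $1$, so Proposition~\ref{prop:univ} gives
\[
Z(S,L^s)=\Exp\Big(-e\,s^h\sum_m m^h\,\frac{\sH_m}{\theta}\,T^m\Big),\qquad s\in\BZ .
\]
The coefficient of $T^n$ is a polynomial in $s$. Its $s^h$-coefficient is
\begin{equation}\label{eq:lowest}
-e\,n^h\sum_{k\mid n}k^{-h-1}\,\psi_k(\sH_{n/k}/\theta).
\end{equation}

We compute the same coefficient through the translation map $S\times K_n(S)\to S^{[n]}$, which is \'etale of degree $n^{2h}$. The bundle $D$ pulls back from the second factor. The class $c_1(L_n)$ pulls back to $n\,c_1(L)+c_1(L_n|_{K_n})$: the mixed K\"unneth term is linear in the sum of the $n$ points, which is zero on $K_n(S)$. Riemann--Roch therefore gives
\[
\chi\big(S^{[n]},\CW\otimes D^{g-1}\otimes L_n^s\big)
=\frac1{n^{2h}}\cdot\frac{J\,e\,(ns)^h}{\theta}\cdot
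\chi\big(K_n(S),\CW\otimes D^{g-1}\otimes L_n^s\big).
\]
Its $s^h$-coefficient is $e\,n^{-h}JR_n/\theta$. Multiplying by $(-1)^n$ and comparing with \eqref{eq:lowest} proves \eqref{eq:group}. M\"obius inversion gives \eqref{eq:inverse}.
\end{proof}

\section{Translations}\label{sec:transl}

\subsection{Fixed point contributions}
In the next statement the exponent $r$ is arbitrary, and we allow $g=0$, in which case $\CW=J=1$.

\begin{prop}\label{prop:trace}
Let $\tau\in S[n]$ have order $k$, and put $m=n/k$ and $S'=S/\langle\tau\rangle$. The trace of $\tau$ on $\chi(K_n(S),\CW\otimes D^r)$ is
\[
(-1)^{(g+r)(n-m)}\,k^{h-1}\,\frac\theta J\ \psi_k\Big(\frac J\theta\,\chi\big(K_m(S'),\CW\otimes D^r\big)\Big).
\]
\end{prop}

\begin{proof}
\emph{The fixed locus.} Let $\pi\colon S\to S'$ be the quotient map. Pulling back subschemes identifies $S'^{[m]}$ with the $\tau$-fixed locus of $S^{[n]}$. Let $\widehat\pi\colon S'\to S$ be the isogeny with $\widehat\pi\circ\pi=[k]$; it has degree $k^{2h-1}$. For $\eta\in S'^{[m]}$ we have
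\[
\mathrm{sum}(\pi^{-1}\eta)=\widehat\pi(\mathrm{sum}\,\eta)+m\tbinom k2\tau .
\]
So $K_n(S)^\tau$ is a disjoint union of $k^{2h-1}$ translates of $K_m(S')$. Let $F$ be one of them.

\emph{The eigenbundles.} Write $\pi_*\oO_S=\bigoplus_{j=0}^{k-1}P^j$, where $P$ is a torsion line bundle and $\tau$ acts on $P^j$ by $\epsilon^j$, with $\epsilon$ a primitive $k$-th root of unity. On $F$ we obtain
\[
\oO^{[n]}=\bigoplus_j(P^j)^{[m]} .
\]
In the same way, the $\epsilon^j$-eigenspace of \eqref{eq:tangent} is the corresponding expression on $S'$, twisted by $P^j$.

Since $P$ is torsion, twisting by it does not change Chern characters. Hence each $\tau$-eigenbundle of $\Omega_{S^{[n]}}|_F$ has the same equivariant Chern roots $y_1,\dots,y_{2m}$ as $\Omega_{S'^{[m]}}|_F$. Of these, $2m-2$ are the roots of $\Omega_F$. The other two are $0$ and $\log q$.

\emph{The Lefschetz formula.} Let $\mathsf N$ be the normal bundle of $F$ in $K_n(S)$. It consists of the eigenbundles with $j\neq0$. By the holomorphic Lefschetz formula \cite{Tho}, the contribution of $F$ is the equivariant integral
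\[
\int_F\frac{\ch_\tau(\CW\otimes D^r)\,\td(F)}{\ch_\tau(\Lambda_{-1}\mathsf N^\vee)} .
\]
Let $\Psi$ multiply equivariant classes of complex degree $i$ by $k^i$, and replace each $\alpha_a$ by $\alpha_a^k$. We use the identity $\prod_j(1-\epsilon^jx)=1-x^k$ and the relation $\CW(S^{[n]})|_{K_n}=J\cdot\CW(K_n)$. They give
\begin{align*}
\ch_\tau\CW(K_n)&=(-1)^{g(n-m)}\,\frac{\psi_kJ}{J}\ \Psi\big(\ch\CW(F)\big),\\
\ch_\tau D&=(-1)^{n-m}\,\Psi(\ch D),\\
\frac{\td(F)}{\ch_\tau(\Lambda_{-1}\mathsf N^\vee)}&=\frac{\theta}{k^h\,\psi_k\theta}\ k^{-\dim F}\,\Psi(\td F).
\end{align*}
The first sign comes from $(-\alpha)^n=(-1)^{n-m}(-\alpha^k)^m$, and the second from $\prod_j\epsilon^{jm}=(-1)^{n-m}$. In the last line, the first factor is the contribution of the two roots $0$ and $\log q$.

Finally, $\int_F\Psi\beta=k^{\dim F}\psi_k\int_F\beta$ for every equivariant class $\beta$. Multiplying by the number $k^{2h-1}$ of components gives the claim.
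\end{proof}

For $r=g-1$ we write $\tr_k$ for this trace. By Propositions~\ref{prop:trace} and~\ref{prop:group}, it depends only on the order $k$ of $\tau$.

\begin{theorem}\label{thm:main}
We have $\ \sH_n/J=(-1)^{n-1}\chi\big(K_n(S),\CW\otimes D^{g-1}\big)_\omega$.
\end{theorem}

\begin{proof}
Since $\omega$ has order $n$, it is nontrivial on $S[k]=(n/k)S[n]$ for each divisor $k>1$ of $n$. So its sum over $S[k]$ vanishes for these $k$. By M\"obius inversion, its sum over the elements of exact order $k$ is $\mu(k)$. Therefore
\begin{align*}
\chi\big(K_n(S),\CW\otimes D^{g-1}\big)_\omega
&=\frac1{n^{2h}}\sum_{k\mid n}\mu(k)\tr_k\\
&=\frac{\theta}{n^{2h}J}\sum_{km=n}\mu(k)\,k^{h-1}(-1)^{n-m}\,\psi_k\Big(\frac{JR_m}\theta\Big).
\end{align*}
Now compare with \eqref{eq:inverse}.
\end{proof}

\subsection{Howe duality}
\begin{proof}[Proof of Theorems~\ref{thm:graded} and~\ref{thm:total}]
Regard $V_\mu\subset V^{\otimes|\mu|}$ as a representation of $\GSp(V)$, with character $\mathrm{sp}_\mu$. The dual Cauchy identity for symplectic groups \cite{BG} reads
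\[
\prod_{i=1}^{n-1}\prod_{a=1}^g\big(\xi_i+q/\xi_i-\alpha_a-q/\alpha_a\big)
=\sum_{\lambda}(-1)^{|\lambda^\dagger|}\,\mathrm{sp}_\lambda(\xi)\,\mathrm{sp}_{\lambda^\dagger}(\alpha).
\]
The usual form has $q=1$. The general one follows by rescaling, because $|\lambda|+|\lambda^\dagger|=g(n-1)$.

Translations preserve the symplectic form. So \eqref{eq:W} and Theorem~\ref{thm:main} give
\[
\frac{\sH_n}J=(-1)^{n-1}\sum_\lambda(-1)^{|\lambda^\dagger|}\,\mathrm{sp}_{\lambda^\dagger}(\alpha)\,
\chi\big(K_n(S),\Omega_\lambda\otimes D^{g-1}\big)_\omega .
\]

On the other hand, $V_\mu$ can occur in $H^i(\Mb_n)$ only if $i\equiv|\mu|\pmod 2$. Each such copy contributes
\[
(-1)^{|\mu|}\,q^{-(i+|\mu|)/2}\,\mathrm{sp}_\mu(\alpha)
\]
to the supertrace of $\gamma^{-1}$. Hence Proposition~\ref{prop:char} gives
\[
\frac{\sH_n}J=\sum_{\mu,i}(-1)^{|\mu|}\,\big[H^i(\Mb_n):V_\mu\big]\,q^{N-(i+|\mu|)/2}\,\mathrm{sp}_\mu(\alpha).
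\]
Compare the coefficients of $\mathrm{sp}_\mu$. Taking $h=1$ proves Theorem~\ref{thm:graded}, and taking $h=2$ proves Theorem~\ref{thm:total}.
\end{proof}

\section{Applications}

In this section $h=2$ and $r=g-1$, unless stated otherwise.

\subsection{Dependence on the genus}
\begin{proof}[Proof of Corollary~\ref{cor:genus}]
Let $\tau$ have order $n/m$. Its fixed locus has dimension $2m-2$, and it acts on $D$ there by $(-1)^{n-m}$. So its trace on $\chi(\Omega_\lambda\otimes D^r)$ is $(-1)^{r(n-m)}$ times a polynomial in $r$ of degree at most $2m-2$. If $n$ is odd, then $n-m$ is even. This proves the claim on the period.

The Riemann--Roch formula for Kummer varieties \cite{NW2}, in which $c_1(D)$ has Beauville--Bogomolov square $-2m$, gives
\[
\chi\big(K_m(A),D^r\big)=m\binom{m-1-mr^2}{m-1}=(-1)^{m-1}m\binom{mr^2-1}{m-1}.
\]
Only $\tau=0$ contributes in degree $2n-2$. Its contribution to the multiplicity has leading coefficient $n^{-4}\operatorname{rk}(\Omega_\lambda)\,n^n/(n-1)!$.

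For $\lambda=\varnothing$, Proposition~\ref{prop:trace} with $\CW=1$ shows that the trace of $\tau$ is
\[
(-1)^{r(n-m)}\,\frac nm\,\chi(K_m(A),D^r).
\]
Summing with the weights $(-1)^{n-1}n^{-4}\mu(n/m)$ gives the stated formula.
\end{proof}

\subsection{Fibred knots}
\begin{proof}[Proof of Corollary~\ref{cor:casson}]
By \eqref{eq:W} and Riemann--Roch, $P_m=(-1)^{m-1}m^{-4}R_m$. Also $J=\det(1-\gamma)$. Dividing \eqref{eq:inverse} by $J$ shows that the stated sum is the supertrace of $\gamma$ on $H^*(\Mb_n)$.

The group $\Gamma=H^1(\Sigma,\BZ/n)$ acts on the twisted $\mathrm{SL}_n$ character variety with quotient $\Mb_n$. The monodromy permutes the $\Gamma$-isotypic summands of the cohomology through its action on the characters of $\Gamma$. For a knot in a homology sphere, $\det(1-\gamma)=\pm1$, so only the trivial character is fixed. The other summands therefore contribute nothing to the trace.

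Finally, $\Delta_\gamma$ is the Alexander polynomial up to sign, and it determines the eigenvalues of every $\gamma^k$.
\end{proof}

\subsection{Chern numbers}
\begin{proof}[Proof of Corollary~\ref{cor:chern}]
By \eqref{eq:group}, the left-hand side of the first formula is $P_n(\gamma)\prod_aw_a$. In \eqref{eq:P} we have
\[
\Delta_\gamma(e^{x})=\prod_a\big(w_a+x^2+O(x^4)\big).
\]
The integral selects degree $2n-2$ in the cohomological variables. Its terms of lowest degree in $w$ therefore come only from
\[
\prod_{a}\prod_i(w_a+x_i^2)=\prod_a\sum_j(-1)^j\,c_{2j}\,w_a^{\,n-1-j}.
\]
This proves the first formula.

Now let $n=p$, and choose $g\geq2$ at least as large as the number of parts of $\nu$. The left-hand side is
\[
\Lef_p(\gamma)+p^{-3}\prod_a\big(2-\alpha_a^p-\alpha_a^{-p}\big),
\]
and $\Lef_p$ has integer coefficients. The Chebyshev expansion for odd $p$ is
\[
2-\alpha^p-\alpha^{-p}=\sum_{j=0}^{p-1}(-1)^j\,b_j\,w^{p-j},
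\qquad b_j=\frac{2p}{2p-j}\binom{2p-j}{j}.
\]
Extract the coefficient of $\prod_a w_a^{p-\nu_a}$ and multiply by $p^4$. As $|\nu|=p-1$ is even, the signs cancel, and we obtain the congruence.

The $p$-adic valuation of $b_j$ is $1$ for $1\leq j\leq(p-1)/2$, and $2$ for $(p+1)/2\leq j\leq p-1$. So $p\prod_ab_{\nu_a}$ has valuation $3$ for $\nu=(p-1)$ and $\nu=(\frac{p-1}2,\frac{p-1}2)$. It has valuation at least $4$ for every other $\nu$.
\end{proof}

\subsection{Examples}
The following cases can be compared with known cohomology groups.

\subsubsection{Rank two}
Here $K_2(A)$ is a K3 surface with $c_1(D)^2=-8$, and each nontrivial translation has eight fixed points. For $\lambda=(j)$, Theorem~\ref{thm:total} shows that the primitive exterior power $\Lambda^{g-j}_0V$ has multiplicity
\[
\frac{j+1}8\Big(2j(j+2)+2r^2-1+(-1)^{j+r}\Big).
\]
For $g=2$ this gives $H^*(\Mb_2)=\BC^6\oplus V^{\oplus2}$.

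To locate the two copies of $V$, take $h=1$. The surface $K_2(E\times\BA^1)$ has one fixed rational curve and four isolated fixed points. Localisation gives $\chi(\Omega\otimes D)=-3-4q$, and each nontrivial translation has trace $1$. So the $\omega$-part is $-1-q$. Theorem~\ref{thm:graded} places the copies of $V$ in degrees $3$ and $5$, in agreement with \cite{Hit}.

\subsubsection{Rank three}
By \eqref{eq:mellit} and \eqref{eq:group},
\[
C_0\,P_m=\lim_{u\to0}u^2\,[T^m]\log\mathsf Z(T;e^u,e^{-u}).
\]
This gives $P_1=1$ and
\begin{align*}
P_2&=\tfrac32C_2+\big(\tfrac14r^2-\tfrac18\big)C_0,\\
P_3&=\tfrac43C_2^2+\tfrac{20}3C_0C_4+\big(2r^2-\tfrac29\big)C_0C_2+\big(\tfrac16r^2(r^2-1)+\tfrac1{27}\big)C_0^2.
\end{align*}
For $g=2$, the supertrace on $H^*(\Mb_3)$ is
\[
P_3-\tfrac1{27}(C_0-3C_2+9)^2=C_2^2+2C_0C_2+6C_0+2C_2-3.
\]
Expanding in irreducible characters,
\[
H^*(\Mb_3)=\BC^{68}\oplus V^{\oplus46}\oplus V_{(1,1)}^{\oplus19}\oplus V_{(2)}^{\oplus5}\oplus V_{(2,1)}^{\oplus2}.
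\]
The total dimension is $429$, in agreement with \cite{Got}.

\end{document}
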